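# Curvature decay and the Bezout estimate on Kähler manifolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $(M^m,\omega)$ be a complete noncompact Kähler manifold with Ricci form $\mathrm{Ric}$ and scalar curvature $\mathcal R$. Mok-Siu-Yau [M-S-Y] brought the Poincaré-Lelong equation $\sqrt{-1}\partial\bar\partial u=\mathrm{Ric}$ into the uniformization problem for such manifolds, and Mok [M1-2] developed their approach into a method of compactification. A basic ingredient of that method is the *Bezout estimate*
$$
\int_M \mathrm{Ric}^m<\infty. \tag{0.1}
$$
Fix $o\in M$. Let $V(r)$ be the volume of the ball $B(r)=B(o,r)$, and let $k(r)$ be the average of $\mathcal R$ over $B(r)$. Ni-Shi-Tam [N-S-T] and Ni-Tam [N-T1] singled out the quantity
$$
\int_0^r s\,k(s)\,ds. \tag{0.2}
$$
When the bisectional curvature is nonnegative, it governs both the growth of the Ricci potential and the volume element of the Kähler-Ricci flow.

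Positive bisectional curvature is by now well understood. Quadratic decay of $k$ is equivalent to maximal volume growth, by the work of Ni [N2], Ni-Tam [N-T2] and Liu [Lu1]. The estimate (0.1) was proved by Liu [Lu3] for maximal volume growth and by Datar-Pingali-Seshadri [D-P-S2] in general. The recent preprint [O] gives a proof of Yau's uniformization conjecture.

Much less is known if only $\mathrm{Ric}\ge0$ is assumed. The Poincaré-Lelong equation need not be solvable, and the Kähler-Ricci flow does not preserve the hypothesis. Yet this is the setting of Yau's question on the Cohn-Vossen inequality in higher dimensions [Y]. Its Kähler form, which goes back to Yang [Ya], is known as the Yang-Yau conjecture (see [D-P-S1-2], [L-Z]). It predicts that $\mathrm{Ric}\ge0$ implies
$$
\limsup_{r\to\infty}\ r^{2p-2m}\int_{B(r)}\mathrm{Ric}^p\wedge\omega^{m-p}<\infty \tag{0.3}
$$
for $1\le p\le m$. The top degree case is (0.1).

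In this paper we determine the rate of curvature decay at which (0.1) holds. On the positive side, the quantity (0.2) controls the total Ricci mass with no assumption on the bisectional curvature or on the volume growth.

**Theorem A.** *Let $M^m$ be a complete noncompact Kähler manifold with $\mathrm{Ric}\ge0$. Then*
$$
\left(\int_M\mathrm{Ric}^m\right)^{1/m}\le C(m)\,\liminf_{r\to\infty}\frac{\int_0^r s\,k(s)\,ds}{\int_1^r s\,V(s)^{-1/m}\,ds}. \tag{0.4}
$$
*In particular, suppose that $\int_0^r sk(s)\,ds=O(\log r)$, as is the case when $k(r)=O(r^{-2})$. Then (0.1) holds. If moreover $\mathrm{Ric}>0$ at one point, then $M$ has maximal volume growth and finite fundamental group.*

The passage from quadratic decay to maximal volume growth was known under quasi-positive bisectional curvature, as recalled above. Chan-Lee [C-L] have just obtained a Riemannian version under nonnegative complex sectional curvature. Theorem A shows that in the Kähler case the Ricci curvature suffices.

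Mok [M2] proved that $M$ is quasi-projective under four hypotheses: positive Ricci curvature, quadratic decay of the curvature tensor, maximal volume growth, and (0.1). See also Liu [Lu2] for the case of maximal volume growth. It follows from (0.4) that the last two hypotheses are consequences of the first two. Hence (Corollary 2.3) *a complete noncompact Kähler manifold of dimension $m\ge2$ with positive Ricci curvature and quadratic curvature decay is quasi-projective.* Some hypothesis besides $\mathrm{Ric}>0$ is needed, because Liu-Zhu [L-Z] have constructed a threefold with $\mathrm{Ric}>0$ and infinite-dimensional third homology.

On the negative side, the exponent $2$ in the decay of $k$ cannot be lowered at all. The conjecture (0.3) fails in every dimension $m\ge2$ and every degree $p\ge2$, already on $\mathbb C^m$.

**Theorem B.** *Let $m\ge2$ and $0<\alpha<\delta<1$. There is a complete Kähler metric on $\mathbb C^m$ with positive and bounded Ricci curvature such that, for all large $r$,*
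$$
C^{-1}r^{2m-\delta}\le V(r)\le Cr^{2m-\delta},\qquad k(r)\le Cr^{-2+\delta},
$$
*and*
$$
r^{2p-2m}\int_{B(r)}\mathrm{Ric}^p\wedge\omega^{m-p}\ge C^{-1}r^{(p-1)\alpha},\qquad 2\le p\le m.
$$
*In particular $\int_{\mathbb C^m}\mathrm{Ric}^m=\infty$.*

A compact Kähler manifold with $\mathrm{Ric}>0$ is simply connected [K]. Our construction shows that in the complete case the fundamental group need not even be finite. This is a Kähler counterpart of the Riemannian example of Nabonnand [Na].

**Theorem C.** *For every $m\ge3$, the manifold $(\mathbb C^*)^{m-2}\times\mathbb C^2$ carries a complete Kähler metric with positive and bounded Ricci curvature.*

Three questions are not addressed here. They are the case $p=1$ of (0.3), whether maximal volume growth alone implies (0.1), and whether a complete Kähler surface with $\mathrm{Ric}>0$ can have infinite fundamental group.

The proof of Theorem A uses only the trace of the Poincaré-Lelong equation, that is, the Poisson equation. Three of its ingredients have earlier sources:

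- Solutions of the Poisson equation were used as weights for holomorphic sections by Ni [N1] and in [N-S-T].
- The conversion of Ricci mass into $L^2$ sections is in the spirit of Nadel-Tsuji [Na-T].
- Gram determinants were used to count functions by Colding-Minicozzi [C-M] and Li [Li]. Their variation with the weight is central in Berman-Boucksom [B-B].

The new step is to vary the weight one dyadic scale at a time, from the outside inward, in such a way that half of the sections always stay outside the ball in question.

The metrics in Theorems B and C are explicit. They come from the ansatz of Gibbons-Hawking [G-H] and Pedersen-Poon [P-P] for Kähler metrics with a circle action. Theorem C was suggested by the Ricci-flat metrics of Collins-Li [Co-L] on complements of two divisors.

The paper is arranged as follows. In §1 we prove (0.4), for any semipositive line bundle. In §2 we apply it to volume growth and compactification. In §3 we construct the examples.

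## §1 The Bezout estimate via the Poisson equation

In §1 and §2, $M^m$ is a complete noncompact Kähler manifold with $\mathrm{Ric}\ge0$. We write $\Delta=g^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}$ and $\mathcal R=\operatorname{tr}_\omega\mathrm{Ric}$. In this section $C,c,C_1,\dots$ are positive constants that depend only on $m$.

Let $L$ be a holomorphic Hermitian line bundle with curvature form $\Theta\ge0$, so that $\Theta=-\sqrt{-1}\partial\bar\partial\log|e|^2$ for a local holomorphic frame $e$. Put $\tau=\operatorname{tr}_\omega\Theta$, and let $k_L(r)$ be the average of $\tau$ over $B(r)$. For $L=K_M^{-1}$ we have $\Theta=\mathrm{Ric}$ and $k_L=k$.

Besides volume comparison, we use four standard facts.

(i) [L-Y] The heat kernel satisfies $H(x,y,t)\le C\,V(x,\sqrt t)^{-1}\exp(-d^2(x,y)/Ct)$, where $V(x,r)$ is the volume of $B(x,r)$.

(ii) [L-S] If $v\ge0$ and $\Delta v\ge-r^{-2}v$ on $B(x,r)$, then $v(x)\le C\,V(x,r)^{-1}\int_{B(x,r)}v$. This is the mean value inequality for the subharmonic function $v\cosh(Ct/r)$ on $M\times\mathbb R$.

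(iii) [C-C, Theorem 6.33] For each $r>0$ there is $\chi\in C_0^\infty(B(2r))$ with $0\le\chi\le1$, $\chi=1$ on $B(r)$, and $|\Delta\chi|\le C_1r^{-2}$.

(iv) [D] Let $v$ be a smooth $\bar\partial$-closed $(0,1)$-form with values in $L^p$ and with compact support in $\{\Theta>0\}$. Then $v=\bar\partial u$ with $\int_M|u|^2\le\int_M|v|^2_{p\Theta}$. This is the $L^2$ estimate for $(m,1)$-forms with values in $L^p\otimes K_M^{-1}$, whose curvature is $p\Theta+\mathrm{Ric}\ge p\Theta$.

The first lemma produces many sections that live on a given compact set.

**Lemma 1.1.** *Let $\Omega$ be a nonempty open set with compact closure in $\{\Theta>0\}$, and put $\mu=\int_\Omega\Theta^m$. For all large $p$ there is a finite-dimensional space $\mathcal H_p$ of $L^2$ holomorphic sections of $L^p$ such that*
$$
\dim\mathcal H_p\ge c\,\mu\,p^m,\qquad \int_\Omega|s|^2\ge\frac14\int_M|s|^2\quad\text{for all } s\in\mathcal H_p. \tag{1.1}
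$$

*Proof.* Let $\rho\ge1$ be a constant to be chosen. The form $\Theta$ is a Kähler metric near $\overline\Omega$. For large $p$, the set $\Omega$ therefore contains at least $c\rho^{-2m}\mu p^m$ disjoint $\Theta$-balls of radius $3\rho/\sqrt p$.

At the center of each ball choose holomorphic coordinates $z$ and a frame $e$ with $|e|^2=\exp(-|z|^2+O(|z|^3))$. The error term is uniform over $\overline\Omega$. Let $\phi$ be a fixed cutoff function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
$$
\sigma=\phi(\sqrt p\,|z|/\rho)\,e^p .
$$
In the coordinates $\sqrt p\,z$, the weight $|e|^{2p}$ tends to the standard Gaussian, and the volume form becomes proportional to the Euclidean one. So for large $p$,
$$
\int_M|\bar\partial\sigma|^2_{p\Theta}\le C\rho^{-2}\int_M|\sigma|^2 .
$$
Fix $\rho=\rho(m)$ with $C\rho^{-2}\le1/16$. The sections $\sigma$ have disjoint supports, so the inequality holds for every $\sigma$ in their linear span.

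Let $s$ be the orthogonal projection of such a $\sigma$ onto the $L^2$ holomorphic sections. By (iv), $\|s-\sigma\|\le\frac14\|\sigma\|$. Hence $\sigma\mapsto s$ is injective, $\|s\|_{L^2(\Omega)}\ge\frac34\|\sigma\|$, and $\|s\|\le\frac54\|\sigma\|$. Take $\mathcal H_p$ to be the image of this map. $\square$

Let $\chi$ be a smooth function on $M$ that is bounded from above. Choose a basis $\{s_i\}$ of $\mathcal H_p$ that is orthonormal for $\int_M|s|^2e^{p\chi}$, and define
$$
\mathcal B_\chi=\sum_i|s_i|^2e^{p\chi}.
$$
The next lemma bounds $\mathcal B_\chi$ using only the trace of the curvature. This is why the Poisson equation can replace the Poincaré-Lelong equation.

**Lemma 1.2.** *Let $U$ be an open set, $U'\subset U$ a compact set, and $b>0$. There is $p_0$, independent of $\chi$, with the following property. If $p\ge p_0$ and $\tau-\Delta\chi\le b$ on $U$, then $\mathcal B_\chi\le C(pb)^m$ on $U'$.*

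*Proof.* For $x\in U'$, the number $\mathcal B_\chi(x)$ is the largest value at $x$ of $v=|s|^2e^{p\chi}$ among all $s\in\mathcal H_p$ with $\int_Mv=1$. Away from the zeros of $s$ we have $\Delta\log v=-p(\tau-\Delta\chi)$. Thus $\Delta v\ge-pb\,v$ on $U$.

Apply (ii) with $r=(pb)^{-1/2}$. For large $p$ we have $B(x,r)\subset U$ and $V(x,r)\ge cr^{2m}$ for all $x\in U'$, and the lemma follows. $\square$

We also need an approximate solution of the Poisson equation. The estimate is of the type found in [N-S-T] and [N-T1, §2].

**Lemma 1.3.** *Let $r\ge2r_0>0$. There is a smooth function $f\le0$ on $M$ such that*
$$
\tau-\Delta f\le C_2\,k_L(2r)\quad\text{on } B(r), \tag{1.2}
$$
$$
-f\le C\int_0^{4r}s\,k_L(s)\,ds+4r_0^2\sup_{B(2r_0)}\tau\quad\text{on } B(r_0). \tag{1.3}
$$

*Proof.* Let $\chi$ be as in (iii), let $P_t$ be the heat semigroup, and put
$$
f=-\int_0^{r^2}P_t(\chi\tau)\,dt .
$$
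On $B(r)$ we have $\tau-\Delta f=P_{r^2}(\chi\tau)$. So (1.2) follows from (i) and volume comparison.

Now let $x\in B(r_0)$, $y\in B(2r)$ and $\rho=d(o,y)$. If $\rho\ge2r_0$, then $d(x,y)\ge\rho/2$. Also $V(x,s)\ge c(s/\rho)^{2m}V(\rho)$ for $s\le\rho$, and $V(x,s)\ge cV(s)$ for $s\ge\rho$. Hence (i) gives
$$
\int_0^{r^2}H(x,y,t)\,dt\le C\int_\rho^{4r}\frac{s\,ds}{V(s)} .
$$
If $\rho<2r_0$, the same bound holds for the integral over $4r_0^2\le t\le r^2$. The remaining part, where $\rho<2r_0$ and $t<4r_0^2$, contributes at most $4r_0^2\sup_{B(2r_0)}\tau$ to $-f(x)$. Multiplying by $\tau(y)$, integrating in $y$ and using Fubini's theorem, we obtain (1.3). $\square$

We can now prove the main estimate. For $L=K_M^{-1}$ it gives (0.4).

**Theorem 1.1.** *Let $\Omega$ and $\mu$ be as in Lemma 1.1. There is a constant $C_\Omega$, independent of $R$, such that for all large $R$*
$$
\mu^{1/m}\int_1^R s\,V(s)^{-1/m}\,ds\le C(m)\int_0^R s\,k_L(s)\,ds+C_\Omega. \tag{1.4}
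$$
*Consequently*
$$
\left(\int_M\Theta^m\right)^{1/m}\le C(m)\,\liminf_{R\to\infty}\frac{\int_0^R s\,k_L(s)\,ds}{\int_1^R s\,V(s)^{-1/m}\,ds}. \tag{1.5}
$$

*Proof.* Choose $r_0\ge1$ with $\Omega\subset B(r_0)$, and put $r_j=2^jr_0$. Given $R\ge r_4$, let $J\ge0$ be determined by $r_{J+4}\le R<r_{J+5}$. Let $f$ be the function of Lemma 1.3 for $r=r_{J+2}$. For $0\le j\le J$ let $\chi_j$ be the cutoff function in (iii) for the radius $r_j$, and set
$$
b_j=c_1\left(\frac{\mu}{V(r_{j+1})}\right)^{1/m},\qquad a_j=\frac{b_jr_j^2}{C_1}.
$$
The constant $c_1=c_1(m)$ is fixed below. Note that $|\Delta(a_j\chi_j)|\le b_j$. We shall estimate $\sum_j a_j$.

Let $I$ be the set of those $j\le J$ for which $b_j\ge C_2k_L(2r)$. Since $k_L(s)\ge 2^{-2m}k_L(2r)$ for $2r\le s\le 4r$, the other indices contribute
$$
\sum_{j\notin I}a_j\le Cr^2k_L(2r)\le C\int_0^Rs\,k_L(s)\,ds. \tag{1.6}
$$

To treat the indices in $I$, fix a basis $s_1,\dots,s_n$ of $\mathcal H_p$ that is orthonormal in the unweighted $L^2$ norm, and define
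$$
\mathcal E(\chi)=\frac1{pn}\log\det\left(\int_M\langle s_i,s_l\rangle\,e^{p\chi}\right)_{1\le i,l\le n}.
$$
Since $f\le0$, we have $\mathcal E(f)\le0$. Differentiating the determinant gives
$$
\frac{d}{d\lambda}\mathcal E(\chi+\lambda\chi_j)=\frac1n\int_M\chi_j\,\mathcal B_{\chi+\lambda\chi_j}. \tag{1.7}
$$

We pass from $f$ to $f+\sum_{j\in I}a_j\chi_j$ by adding the terms in order of *decreasing* $j$. While the $j$-th term is being added, the weight is
$$
\chi=f+\sum_{i\in I,\ i>j}a_i\chi_i+\lambda\chi_j,\qquad 0\le\lambda\le a_j .
$$
The ball $B(r_{j+1})$ contains the support of $\chi_j$, and on this ball every $\chi_i$ with $i>j$ is constant. By (1.2) and the definition of $I$, it follows that $\tau-\Delta\chi\le2b_j$ on $B(r_{j+1})$. By Lemmas 1.1 and 1.2, for large $p$ the derivative (1.7) is at most
$$
\frac{C(2pb_j)^m\,V(r_{j+1})}{c\,\mu\,p^m}=\frac{C(2c_1)^m}{c}.
$$
Fix $c_1$ so that this number equals $\frac12$. Then
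$$
\mathcal E\Big(f+\sum_{j\in I}a_j\chi_j\Big)\le\frac12\sum_{j\in I}a_j. \tag{1.8}
$$

On the other hand, every $\chi_j$ equals $1$ on $\Omega$. The second inequality in (1.1) therefore bounds each eigenvalue of the final Gram matrix from below, and we get
$$
\mathcal E\Big(f+\sum_{j\in I}a_j\chi_j\Big)\ge\inf_\Omega f+\sum_{j\in I}a_j-\frac{\log4}p. \tag{1.9}
$$
Compare (1.8) with (1.9) and let $p\to\infty$, with $R$ fixed. This gives $\sum_{j\in I}a_j\le2\sup_\Omega(-f)$. Together with (1.3) and (1.6),
$$
\sum_{j=0}^Ja_j\le C\int_0^Rs\,k_L(s)\,ds+8r_0^2\sup_{B(2r_0)}\tau .
$$
By volume comparison, $a_j\ge c\,\mu^{1/m}\int_{r_j}^{32r_j}sV(s)^{-1/m}ds$. Since $R<32r_J$, this proves (1.4).

The integral on the left of (1.4) tends to infinity with $R$, because $V(s)\le Cs^{2m}$. Divide by it, let $R\to\infty$, and then let $\Omega$ exhaust $\{\Theta>0\}$. Since $\Theta^m=0$ outside this set, (1.5) follows. If the set is empty, (1.5) is trivial. $\square$

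## §2 Volume growth and compactification

Let $\nu=\lim_{r\to\infty}r^{-2m}V(r)$. The manifold has *maximal volume growth* if $\nu>0$. The first corollary completes the proof of Theorem A.

**Corollary 2.1.** *Suppose that*
$$
a=\liminf_{r\to\infty}\frac1{\log r}\int_0^rs\,k(s)\,ds<\infty .
$$
*Then*
$$
\int_M\mathrm{Ric}^m\le C(m)\,a^m\,\nu. \tag{2.1}
$$
*If in addition $\mathrm{Ric}>0$ at one point, then $a>0$, $M$ has maximal volume growth, and $\pi_1(M)$ is finite.*

*Proof.* As $r\to\infty$, the quotient $(\log r)^{-1}\int_1^rsV(s)^{-1/m}ds$ tends to $\nu^{-1/m}\in(0,\infty]$. So (2.1) follows from (0.4).

If $\mathrm{Ric}>0$ at a point, the left side of (2.1) is positive, and hence so are $a$ and $\nu$. A complete manifold with $\mathrm{Ric}\ge0$ and maximal volume growth has finite fundamental group [A]. $\square$

**Remark 2.1.** The conclusion $a>0$ is the gap estimate (2.11) of [N-T1]. There it is proved through the Kähler-Ricci flow, for bounded nonnegative bisectional curvature. The inequality (2.1) gives an explicit lower bound for $a$.

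Slower decay also forces a lower bound on the volume.

**Corollary 2.2.** *Suppose that $\mathrm{Ric}>0$ at one point and that $k(r)=O(r^{-\theta})$, where $0<\theta\le2$. Then $V(r)\ge c\,r^{m\theta}$ for some $c>0$ and all $r\ge1$.*

*Proof.* For $\theta=2$ this is Corollary 2.1. For $\theta<2$, the left side of (1.4) is at least $\frac12\mu^{1/m}(R^2-1)V(R)^{-1/m}$, while the right side is $O(R^{2-\theta})$. $\square$

Pointwise quadratic decay does not obviously give $k(r)=O(r^{-2})$ when the volume grows slowly. Here we need the full strength of (0.4).

**Corollary 2.3.** *Let $m\ge2$, and suppose that $a'=\limsup_{x\to\infty}d^2(o,x)\,\mathcal R(x)<\infty$. Then*
$$
\int_M\mathrm{Ric}^m\le C(m)\,(a')^m\,\nu. \tag{2.2}
$$
*If $\mathrm{Ric}>0$ and $|\mathrm{Rm}|(x)\le C(1+d(o,x))^{-2}$ on $M$, then $M$ is biholomorphic to a quasi-projective variety.*

*Proof.* Let $a''>a'\nu^{1/m}$. Outside a compact set we have $\mathcal R(x)\le a''\,V(d(o,x))^{-1/m}$. Moreover,
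$$
\int_{B(s)}V(d(o,x))^{-1/m}\,dx=\frac m{m-1}V(s)^{1-1/m},
$$
and this tends to infinity with $s$, since $M$ has infinite volume. Therefore $\limsup_{s\to\infty}k(s)V(s)^{1/m}\le2a''$, and (2.2) follows from (0.4).

Under the additional hypotheses, (2.2) shows both that $\int_M\mathrm{Ric}^m<\infty$ and that $\nu>0$. Mok's theorem [M2] states that a complete noncompact Kähler manifold with positive Ricci curvature, quadratic curvature decay, maximal volume growth and $\int_M\mathrm{Ric}^m<\infty$ is biholomorphic to a quasi-projective variety. $\square$

## §3 Metrics with infinite Ricci mass or infinite fundamental group

We construct metrics on $\mathbb C^d\times\mathbb C^N$, with coordinates $(z,w)$, $d\ge1$ and $m=d+N$. We start from the product of flat $\mathbb C^d$ with a $U(N)$-invariant metric of positive Ricci curvature. We then deform it so that the normal bundle of $\{w=0\}$ acquires a small positive curvature.

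The variable $y\ge0$ will be the moment map of the scalar circle action on $w$. We treat two cases together:

- **Case I.** $N=1$, $0<\beta<1$, $e=2$, and $x(\zeta)=\zeta\in\mathbb R^2$ for $\zeta\in\mathbb C$.
- **Case II.** $N=2$, $\beta=-\frac12$, $e=1$, and $x(\zeta)=\operatorname{Re}\zeta\in\mathbb R$.

For a large constant $\Lambda$, put
$$
Y=1+y,\qquad \eta=\frac yY,\qquad A=\Lambda Y^{-\beta},\qquad E_0=yA,\qquad \theta_0=\frac y{1+E_0},
$$
$$
\sigma_0=\frac{N+(N-1+\beta\eta)E_0}{(1+E_0)^2}.
$$
The notation $P\asymp Q$ means that $P/Q$ lies between two positive constants.

**Lemma 3.1.** *On $[0,\infty)$ we have $\sigma_0\asymp Y^{\beta-1}$ and $-\sigma_0'\asymp Y^{\beta-2}$. If $\Lambda$ is large enough, then also*
$$
\sigma_0\,AY\,(1+E_0)\ge18. \tag{3.1}
$$

*Proof.* As $y\to\infty$, $\sigma_0$ is asymptotic to $(N-1+\beta)Y^{\beta-1}/\Lambda$, and this relation may be differentiated. Clearly $\sigma_0>0$. For the first assertion it therefore suffices to show that $\sigma_0'<0$ on $[0,\infty)$.

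In Case I we have $\sigma_0=\theta_0'$, and $\theta_0=yh/(y+h)$ with $h=Y^\beta/\Lambda$. Thus
$$
\sigma_0'=-\frac{2(h-yh')^2}{(y+h)^3}+\frac{y^2h''}{(y+h)^2}<0,
$$
because $h-yh'=h(1-\beta\eta)>0$ and $h''<0$.

In Case II, the coefficient $\kappa=1-\eta/2\in(\frac12,1]$ is decreasing in $y$, and $E_0'>0$. The function $(2+\kappa E_0)/(1+E_0)^2$ is nondecreasing in $\kappa$ and has negative derivative in $E_0$. So again $\sigma_0'<0$.

In Case II the left side of (3.1) is at least $\Lambda/2$. In Case I, since $\eta AY=E_0$, it equals
$$
\frac{AY+\beta E_0^2}{1+E_0}\ge\frac{\Lambda+\beta E_0^2}{1+E_0}.
$$
In both cases (3.1) holds for large $\Lambda$. $\square$

Fix such a $\Lambda$. Put
$$
b=\frac e2-\frac1{2-\beta}\in\Big(0,\frac12\Big),\qquad \lambda(y)=\frac{\Lambda Y^{2-\beta}}{(2-\beta)^2}.
$$
We choose a measure $\mu$ on $\mathbb R^e$. In Case I, let $d\mu=(1+|\xi|)^{\alpha-2}d\xi$, where $0<\alpha<2b$. In Case II, let $\mu$ be the unit mass at $0$. For small $\varepsilon>0$ define
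$$
f(\zeta,y)=\varepsilon\int\frac{d\mu(\xi)}{(\lambda(y)+|x(\zeta)-\xi|^2)^{b}},\qquad
F(\zeta,y)=\varepsilon\int\frac{d\mu(\xi)}{(\lambda(y)+|x(\zeta)-\xi|^2)^{b+1}} .
$$
From now on, constants may depend on $d,\alpha,\beta,\Lambda$. They do not depend on $\varepsilon$ until $\varepsilon$ has been fixed.

**Lemma 3.2.** *The functions $f$ and $F$ are smooth and positive, and they satisfy*
$$
f_{yy}+Af_{\zeta\bar\zeta}=0,\qquad -f_y=\frac{b\,AY}{2-\beta}F,\qquad |f_{\zeta\bar\zeta}|\le3bF, \tag{3.2}
$$
$$
f+Y|f_y|+Y^2|f_{yy}|+Y^{2-\beta}F\le C\varepsilon,\qquad |f_\zeta|^2+Y^2|f_{\zeta y}|^2\le C\varepsilon F. \tag{3.3}
$$

*Proof.* In Case I the integrand of $f/\varepsilon$ with respect to $d\xi$ is at most
$$
C(1+|x-\xi|)^{\alpha-2-2b}+C(1+|\xi|)^{\alpha-2-2b}.
$$
Since $\alpha<2b$, we get $f\le C\varepsilon$. In Case II this bound is obvious. We may differentiate under the integral sign.

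Let $G=\lambda+|x-\xi|^2$. We have
$$
\lambda'=\frac{AY}{2-\beta},\qquad (\lambda')^2=A\lambda,\qquad \lambda''=\frac{1-\beta}{2-\beta}A .
$$
Therefore
$$
(G^{-b})_{yy}=Ab\Big[(b+1)\lambda\,G^{-b-2}-\frac{1-\beta}{2-\beta}\,G^{-b-1}\Big],
$$
$$
(G^{-b})_{\zeta\bar\zeta}=b\Big[(b+1)|x-\xi|^2G^{-b-2}-\frac e2\,G^{-b-1}\Big].
$$
Since $b+1=\frac{1-\beta}{2-\beta}+\frac e2$, these formulas give (3.2).

Each $y$-derivative of the kernel costs a factor of at most $C/Y$. A $\zeta$-derivative costs a factor of at most $CG^{-1/2}$. Finally, $F\le f/\lambda$, and $\varepsilon\int G^{-b-1/2}d\mu\le\sqrt{fF}$ by the Cauchy-Schwarz inequality. This gives (3.3). $\square$

We now define the metric. Write
$$
f_j=f(z_j,y),\qquad F_j=F(z_j,y),\qquad W_j=1+f_j,\qquad S=1+\sum_{j=1}^df_j .
$$
Choose smooth real functions $q_0,q_1$ on $\mathbb C$ with $(q_0)_{\zeta\bar\zeta}=f(\zeta,0)$ and $(q_1)_{\zeta\bar\zeta}=-f_y(\zeta,0)$. In Case II take them to be functions of $\operatorname{Re}\zeta$. Set
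$$
t(z,y)=\log y+\int_0^yAS\,dy'+\sum_jq_1(z_j),
$$
$$
\Phi(z,y)=\sum_j\big(|z_j|^2+q_0(z_j)\big)-\int_0^yt\,dy' .
$$
The symbols $\partial_j,\partial_{\bar l}$ will denote derivatives in $z_j,\bar z_l$ with $y$ held fixed. By the first equation in (3.2),
$$
\partial_j\partial_{\bar l}\,t=-\delta_{jl}\,\partial_yf_j,\qquad \partial_j\partial_{\bar l}\,\Phi=\delta_{jl}W_j. \tag{3.4}
$$
Put
$$
E=E_0S,\qquad \theta=\frac1{t_y}=\frac y{1+E},\qquad D=\theta\,\partial_y .
$$
Note that $\theta\asymp\theta_0\asymp yY^{\beta-1}$.

The function $e^t$ is $y$ times a smooth positive function. It has positive $y$-derivative and tends to infinity with $y$. Hence the equation $e^{t(z,y)}=|w|^2$ defines a smooth function $y\ge0$ on $\mathbb C^d\times\mathbb C^N$, and the map $(z,w)\mapsto(z,y)$ is proper. We set
$$
u=\Phi+yt,\qquad \omega=\sqrt{-1}\partial\bar\partial u .
$$
On $\{w\ne0\}$ let
$$
\vartheta=\partial\log|w|^2-\sum_j\partial_jt\,dz_j=\theta^{-1}\partial y,\qquad \omega_{FS}=\sqrt{-1}\partial\bar\partial\log|w|^2 .
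$$

**Lemma 3.3.** *The form $\omega$ is a complete Kähler metric on $\mathbb C^m$. On $\{w\neq0\}$ it is given by*
$$
\omega=\sum_jW_j\sqrt{-1}\,dz_j\wedge d\bar z_j+\omega',\qquad \omega'=\theta\sqrt{-1}\,\vartheta\wedge\bar\vartheta+y\,\omega_{FS}. \tag{3.5}
$$
*Define*
$$
\psi=-\log\Big(\theta\,y^{N-1}\prod_jW_j\Big),\qquad \sigma=-D\psi,\qquad H_{j\bar l}=\partial_j\partial_{\bar l}\psi-\delta_{jl}\,\sigma\,\partial_yf_j .
$$
*Then*
$$
\begin{aligned}
\mathrm{Ric}={}&\sum_{j,l}H_{j\bar l}\sqrt{-1}\,dz_j\wedge d\bar z_l-2\operatorname{Re}\Big(\sum_j\partial_j\sigma\,\sqrt{-1}\,dz_j\wedge\bar\vartheta\Big)\\
&-\theta\sigma_y\sqrt{-1}\,\vartheta\wedge\bar\vartheta+(N-\sigma)\,\omega_{FS}.
\end{aligned} \tag{3.6}
$$

*Proof.* For a real function $h(z,y)$ we have $\partial h=\sum_j\partial_jh\,dz_j+(Dh)\vartheta$. Apply $\bar\partial$ and use the identity $D\partial_jh-(Dh)\,D\partial_jt=\partial_jDh$. This gives
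$$
\begin{aligned}
\sqrt{-1}\partial\bar\partial h={}&\sum_{j,l}\big(\partial_j\partial_{\bar l}h-(Dh)\,\partial_j\partial_{\bar l}t\big)\sqrt{-1}\,dz_j\wedge d\bar z_l\\
&+2\operatorname{Re}\Big(\sum_j(\partial_jDh)\sqrt{-1}\,dz_j\wedge\bar\vartheta\Big)+(D^2h)\sqrt{-1}\,\vartheta\wedge\bar\vartheta+(Dh)\,\omega_{FS}.
\end{aligned} \tag{3.7}
$$
Since $Du=y$, formulas (3.7) and (3.4) give (3.5).

The terms containing $\log y$ cancel in $u$. So $u$ is smooth across $\{w=0\}$, and
$$
u=\Phi(z,0)+e^{-\sum_j q_1(z_j)}|w|^2+O(|w|^4).
$$
Hence $\omega>0$ there as well. We have $|\partial z_j|^2\le1$ and $|\partial y|^2=\theta\le y$. Thus $|z|+\sqrt y$ is a proper Lipschitz function, and $\omega$ is complete.

By (3.5), the determinant of the metric in the coordinates $(z,w)$ is $|w|^{-2N}\theta\,y^{N-1}\prod_jW_j$. Therefore $\mathrm{Ric}=N\omega_{FS}+\sqrt{-1}\partial\bar\partial\psi$, and (3.6) follows from (3.7) and (3.4). $\square$

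**Proposition 3.1.** *If $\varepsilon$ is small enough, then on all of $\mathbb C^m$*
$$
\mathrm{Ric}\ge c\Big(\sum_jF_j\sqrt{-1}\,dz_j\wedge d\bar z_j+Y^{\beta-2}\omega'\Big)>0. \tag{3.8}
$$
*Moreover $\mathcal R\le CY^{\beta-2}$ in Case I, and $\mathcal R\le CY^{-1}$ in Case II.*

*Proof.* We first compare $\sigma$ with $\sigma_0$. From the definitions,
$$
\begin{aligned}
\sigma&=\theta_y+(N-1)\frac\theta y+\theta\sum_j\frac{\partial_yf_j}{W_j}\\
&=\frac{N+(N-1+\beta\eta)E}{(1+E)^2}+\theta\sum_j\Big(\frac1{W_j}-\theta A\Big)\partial_yf_j .
\end{aligned}
$$
Put $\gamma=E_0/(1+E_0)$ and $X=\gamma\sum_jf_j$, so that $1+E=(1+E_0)(1+X)$ and $\theta A=\gamma/(1+X)$. Then
$$
(1+E_0)\,\sigma=\frac{N(1-\gamma)+(N-1+\beta\eta)(\gamma+X)}{(1+X)^2}+\frac1{1+X}\sum_j\Big(\frac1{W_j}-\frac\gamma{1+X}\Big)\,y\,\partial_yf_j .
$$
The right side reduces to $(1+E_0)\sigma_0$ when $X$ and all the $y\,\partial_yf_j$ are replaced by zero. We also have
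$$
\gamma\le C\eta,\qquad |\gamma'|+|\eta'|\le C/Y,\qquad 1+E_0\asymp Y^{1-\beta},\qquad |E_0'|\le CY^{-\beta}.
$$
So (3.3) and the chain rule give
$$
|\sigma-\sigma_0|+Y|\sigma_y-\sigma_0'|\le C\varepsilon Y^{\beta-1},\qquad |\partial_j\sigma|^2\le C\varepsilon\,\eta^2Y^{2\beta-2}F_j. \tag{3.9}
$$
Note that $\sigma=N$ at $y=0$. For small $\varepsilon$, Lemma 3.1 and (3.9) imply
$$
-\sigma_y\asymp Y^{\beta-2},\qquad N-\sigma\asymp\eta,\qquad |\partial_j\sigma|^2\le C\varepsilon F_j\,(-\theta\sigma_y). \tag{3.10}
$$

Next we estimate $H$. Since $\theta^{-1}=y^{-1}+AS$,
$$
\partial_j\partial_{\bar l}\psi=\delta_{jl}\Big[\Big(\theta A-\frac1{W_j}\Big)\partial_j\partial_{\bar j}f_j+\frac{|\partial_jf_j|^2}{W_j^2}\Big]-(\theta A)^2\,\partial_jf_j\,\overline{\partial_lf_l}.
$$
Here $\theta A\le1$ and $\theta A-W_j^{-1}=-(1+E_0)^{-1}+O(\varepsilon)$. By (3.3), the terms quadratic in $f$ lie between $\pm C\varepsilon\operatorname{diag}(F_j)$. Using (3.2), (3.9), the bound $2-\beta<3$, and then (3.1), we obtain
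$$
H\ge b\Big(\frac{\sigma_0AY}3-\frac3{1+E_0}-C\varepsilon\Big)\operatorname{diag}(F_j)\ge b\Big(\frac{\sigma_0AY}6-C\varepsilon\Big)\operatorname{diag}(F_j).
$$
Since $\sigma_0AY\asymp1$, for small $\varepsilon$ the same formulas give the two-sided bound
$$
c\operatorname{diag}(F_j)\le H\le C\operatorname{diag}(F_j). \tag{3.11}
$$

By (3.11) and the last inequality in (3.10), the mixed term in (3.6) is absorbed by half of the first and third terms once $\varepsilon$ is small. Also $N-\sigma\ge c\,yY^{\beta-2}$. This proves the first inequality in (3.8) on $\{w\ne0\}$. By (3.5), $\omega'$ extends smoothly across $\{w=0\}$, so the inequality holds everywhere. The middle expression in (3.8) is at least $c\min(F_1,\dots,F_d,Y^{\beta-2})\,\omega$, which is positive.

Finally,
$$
\mathcal R=\sum_j\frac{H_{j\bar j}}{W_j}-\sigma_y+(N-1)\frac{N-\sigma}y .
$$
The upper bounds on $\mathcal R$ follow from (3.3), (3.10) and (3.11). $\square$

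Fix such an $\varepsilon$. Since $\mathrm{Ric}>0$ and $\mathcal R$ is bounded, the Ricci curvature is bounded.

*Proof of Theorem B.* Use Case I with $d=m-1$ and $\beta=2(1-\delta)/(2-\delta)$. Then $2b=\delta$ and $2/(2-\beta)=2-\delta$, so the given $\alpha$ is admissible in the definition of $\mu$.

Let $o$ be the origin, and put $\ell(y)=\int_0^y\theta_0^{-1/2}$. Then $\ell(y)\asymp y^{1-\beta/2}$ for $y\ge1$. The functions $z_j$ and $\ell(y)$ are Lipschitz. Conversely, we can join $o$ to $(z,0)$ inside $\{w=0\}$, and then $(z,0)$ to $(z,w)$ along a ray. By (3.5) these paths have lengths at most $C|z|$ and $C\ell(y)$. Hence $d(o,\cdot)\asymp|z|+\ell(y)$, and for large $r$
$$
\{|z|\le cr,\ y\le cr^{2-\delta}\}\subset B(r)\subset\{|z|\le Cr,\ y\le Cr^{2-\delta}\}.
$$
By (3.5), the map $(z,w)\mapsto(z,y)$ pushes the volume forward to a constant multiple of $\prod_jW_j$ times Lebesgue measure on $\mathbb C^d\times[0,\infty)$. Therefore $V(r)\asymp r^{2m-\delta}$.

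The function $Y^{\beta-2}$ is integrable on $[0,\infty)$. So $\int_{B(r)}\mathcal R\le Cr^{2m-2}$, and hence $k(r)\le Cr^{-2+\delta}$.

For $y\le1$, restricting the integral that defines $F$ to $|\xi-z_j|\le1$ gives $F_j\ge c(1+|z_j|)^{\alpha-2}$. By (3.8), on the set $\{y\le1\}$ we have
$$
\mathrm{Ric}^p\wedge\omega^{m-p}\ge c\,F_1\cdots F_{p-1}\,\omega^m .
$$
Integrate this over $\{|z|\le cr,\ y\le1\}$. Each of the first $p-1$ variables $z_j$ contributes a factor $cr^\alpha$, and each of the other $m-p$ contributes a factor $cr^2$. Thus
$$
\int_{B(r)}\mathrm{Ric}^p\wedge\omega^{m-p}\ge c\,r^{2(m-p)+(p-1)\alpha}. \qquad\square
$$

*Proof of Theorem C.* Use Case II with $d=m-2$. The potential $u$ depends on $z$ only through $\operatorname{Re}z$. So $\omega$ descends to $(\mathbb C^d/\sqrt{-1}\,\mathbb Z^d)\times\mathbb C^2\cong(\mathbb C^*)^{m-2}\times\mathbb C^2$. The quotient metric is complete, and its Ricci curvature is positive and bounded. $\square$

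**Corollary 3.1.** *Every finitely generated, torsion-free, virtually abelian group is the fundamental group of a complete Kähler manifold with positive Ricci curvature.*

*Proof.* Such a group $\Gamma$ is an extension of a finite group $Q$ by $\mathbb Z^l$. It therefore embeds in the wreath product $\mathbb Z^l\wr Q$, and hence in $\mathbb Z^d\rtimes S_d$ for some $d\ge1$.

The latter group acts properly on $\mathbb C^d\times\mathbb C^2$ by imaginary translations and permutations of the $z_j$, and it preserves the metric of Case II. Stabilizers are finite, so the torsion-free group $\Gamma$ acts freely. The quotient by $\Gamma$ is the required manifold. $\square$

**Remark 3.1.** In Theorem B the coordinates $z_1,\dots,z_{m-1}$ are holomorphic functions of linear growth, although the volume growth is not maximal. Under positive bisectional curvature, one nonconstant holomorphic function of polynomial growth already forces maximal volume growth [Lu1]. So that implication fails for positive Ricci curvature, whereas the implication from quadratic decay to maximal volume growth survives by Corollary 2.1.
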